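# Algebraic geometry codes at capacity over fields of constant size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that ordinary algebraic geometry (AG) codes over a fixed finite field can be list decoded up to capacity in deterministic polynomial time, with lists of constant size. The same codes have proximity gaps up to capacity, with a soundness error that is independent of the block length for any fixed slack. No folding, subcodes or randomness are used. The results hold for every curve of genus $g$ over a prime field with $N$ rational points, and every set of $n$ of these points with $Cg\le n\le N/C$, where $C$ depends only on the gap to capacity. We also construct such curves in polynomial time.

## 1. Introduction

Let $P_1,\dots,P_n$ be distinct rational points on a curve of genus $g$. Let $G$ be a divisor of degree $m$, with $0\le m<n$, whose support avoids them. The AG code
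$$\mathcal C=\{(f(P_1),\dots,f(P_n)):f\in\mathcal L(G)\}$$
has dimension at least $m+1-g$ and distance at least $n-m$. AG codes keep the multiplicative structure of Reed–Solomon (RS) codes while allowing unbounded length over a fixed field. We ask whether list decoding and proximity gaps for them extend from the Johnson radius $n-\sqrt{mn}$ to nearly $n-m$.

### Previous results

* **Decoding AG codes.** Guruswami and Sudan [GS] decode up to the Johnson radius. Efficient decoding at capacity is known after folding or passing to subcodes [GX, GR]. Randomly punctured AG codes reach capacity combinatorially [BDGZ], but that result gives no decoder.
* **Proximity gaps for AG codes.** Li, Xing, Yuan and Zhu [LXYZ] prove correlated agreement with slack and soundness $O(1/q)$ below half the designed distance. They prove mutual correlated agreement with soundness $O(n/q)$ below the Johnson radius. They also give AG codes over a fixed field with no nontrivial soundness just beyond half the distance.
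* **RS codes.** Brakensiek, Chen, Putterman, Zhang and Zheng [BCPZZ] decode RS codes over prime fields up to capacity. Jeronimo [J] proves list size $n^{O(1)}$ and soundness $n^{O(1)}/q$ there; see also [HKS]. These arguments need the characteristic to exceed the degree of the messages. In fixed characteristic, lists can be superpolynomial just beyond the Johnson radius [AGG].
* **Other codes.** Proximity gaps at capacity are known for random ensembles and subspace-design codes [GG, GGSW]. Explicit constant-alphabet subspace-design codes exist [GGH], but they are expander-based and have vector alphabets.

To our knowledge, no asymptotically good family of ordinary AG codes over a fixed field was known to be efficiently decodable up to capacity, or to have proximity gaps there.

### New results

Let $p$ be prime and put $\mathbb F=\overline{\mathbb F}_p$. Let $\mathcal X/\mathbb F_p$ be a smooth, projective, geometrically irreducible curve of genus $g$, with $N=|\mathcal X(\mathbb F_p)|$. The $P_i$ are arbitrary distinct points of $\mathcal X(\mathbb F_p)$. The divisor $G$ and the code may be taken over any subfield $\mathbb E\subseteq\mathbb F$.

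For every $\gamma\in(0,1)$ and integer $L\ge1$ there is a constant $C=C(\gamma,L)$ such that Theorems 1–3 hold whenever
$$Cg\le n\le N/C.\tag{$*$}$$
For an integer $\ell\ge0$ put $M=(p(\ell+1))^C$. This number does not depend on $n$ or $\mathbb E$.

**Theorem 1 (structure).** Let each of $S_1,\dots,S_n\subset\mathbb E[Z]$ consist of at most $L$ polynomials of degree at most $\ell$. Call $(z,f)\in\mathbb E\times\mathcal L(G)$ *close* if
$$f(P_i)\in\{y(z):y\in S_i\}\quad\text{for at least }m+\gamma n\text{ indices }i.$$
There are at most $M$ exceptional values of $z$, and at most $M$ polynomials $v\in\mathcal L(G)[Z]$ of degree at most $\ell$, such that every close pair with $z$ not exceptional satisfies $f=v(z)$ for one of these $v$.

**Theorem 2 (list decoding and list recovery).** Let $\mathbb E=\mathbb F_q$, and let $S_i\subseteq\mathbb F_q$ have size at most $L$. At most $p^C$ functions $f\in\mathcal L(G)$ satisfy $f(P_i)\in S_i$ for at least $m+\gamma n$ indices. For one-point codes they can be found deterministically in time polynomial in $n$, $p$, $\log q$ and the description length of the curve. The exponent depends only on $\gamma$ and $L$.

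**Theorem 3 (proximity gaps).** Let $\mathbb E=\mathbb F_q$, $\ell\ge1$, $\varepsilon>0$ and $0\le e\le n-m-\gamma n$. Let $u(Z)=\sum_{j=0}^\ell u_jZ^j$ with $u_j\in\mathbb F_q^n$.

1. *Correlated agreement.* Suppose $u(z)$ is within distance $e$ of $\mathcal C$ for more than $M(\ell+\lceil\ell/\varepsilon\rceil)$ values of $z$. Then $u_0,\dots,u_\ell$ agree with codewords outside a common set of at most $(1+\varepsilon)e$ coordinates.
2. *Mutual correlated agreement.* For all but $M(1+\ell n)$ values of $z$, whenever $u(z)$ agrees with a codeword on a set $A$ of size at least $n-e$, every $u_j$ agrees with a codeword on $A$.

**Theorem 4 (explicit families).** Fix $L$ and $\rho,\gamma>0$ with $\rho+\gamma<1$, and fix a prime $p\ge p_0(\gamma,L)$. For every large $n$ one can construct, in deterministic polynomial time, a one-point AG code over $\mathbb F_p$ of length $n$ and rate at least $\rho$ with the following property. Over every extension $\mathbb F_q$, the conclusions of Theorems 2 and 3 hold at radius $(1-\rho-\gamma)n$, with $C=C(\gamma/2,L)$.

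Thus, for any fixed slack, one fixed field gives any prescribed soundness error for correlated agreement, at unbounded lengths and at radius near capacity.

**Limitations.** The constants are very large. Condition $(*)$ allows only a constant fraction of the rational points, like the condition $p\ge Cn$ in the all-rate theorem of [BCPZZ]. The prime field cannot be replaced by an arbitrary finite field, even in genus zero [AGG]. In particular, Garcia–Stichtenoth towers are not covered.

### Method

Every close $f$ satisfies a differential equation, by the hidden-derivative method of [BCPZZ]. It also satisfies a linear equation in its Frobenius conjugates, by the method of [GX]. Since $p$ is constant, the differential equation determines only about $p$ Taylor coefficients of $f$ from its initial conditions. The RS arguments therefore fail.

Our main new step, in Section 4, uses those $p$ coefficients at many rational points simultaneously, in the spirit of Stepanov's method and [SV]. It produces an *algebraic* equation for $f$ whose degree is independent of $n$. A form of Drinfeld's lemma then bounds the number of exceptional $z$ independently of $n$.

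## 2. Conventions

Implied constants depend only on $\gamma$ and $L$, and $C$ is chosen larger than finitely many of them. A quantity is *small* if it is at most $(p(\ell+1))^{O(1)}$. To *discard* $z$ is to declare it exceptional. "Rational" means $\mathbb F_p$-rational.

The Weil bound gives $Cn\le N\le p+1+2g\sqrt p\le3pn$. Hence $p\ge C/3$.

We prove Theorem 1 for an arbitrary set $\mathcal A$ of close pairs, with the extra conclusion that each $v$ is the Lagrange interpolant of $\ell+1$ pairs in $\mathcal A$. In this form it suffices to treat $\mathbb E=\mathbb F$.

It also suffices to treat $G=mP_\infty$, where $P_\infty$ is a rational point different from the $P_i$. Indeed, multiply all functions by a nonzero $u\in\mathcal L((m+g)P_\infty-G)$, multiply $S_i$ by $u(P_i)$, and halve $\gamma$. We may still assume $m\le n$, since otherwise no pair is close.

Let $K=\mathbb F(\mathcal X)$, and let $\mathcal O\subset K$ be the ring of functions regular outside $P_\infty$. The *height* $\operatorname{ht}f$ of $f\in\mathcal O$ is its pole order at $P_\infty$. By Riemann–Roch, for real $x\ge0$ the functions of height at most $x+g$ form a space of dimension greater than $x$. We write $\mathcal O_P$ for the local ring at $P$.

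We use two operators.

* **A derivation $\partial$.** The tangent bundle twisted by $(3g-2)P_\infty$ has degree $g$, so it has a nonzero section $\partial$ over $\mathbb F_p$. This derivation preserves $\mathcal O$, raises height by at most $3g$, and vanishes at no more than $g$ points other than $P_\infty$.
* **An automorphism $\sigma$ of $K$.** It fixes $\mathbb F_p(\mathcal X)$ and raises constants to the $p$-th power. It preserves $\mathcal O$ and heights, and commutes with $\partial$. At every rational $P\ne P_\infty$,
$$(\sigma f)(P)=f(P)^p\qquad(f\in\mathcal O).\tag{1}$$

Extend $\sigma$ to polynomials by sending $Z$ to $Z^p$ and fixing all other variables. Then $\sigma(A(z,f))=(\sigma A)(z,\sigma f)$ for $z\in\mathbb F$.

## 3. Two equations

The first lemma adapts [BCPZZ] to curves.

**Lemma 5.** There are $d=O(1)$ and a nonzero $Q\in\mathcal O[Z,Y_0,\dots,Y_d]$ such that
$$Q(z,f,\partial f,\dots,\partial^df)=0$$
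for every close pair. The polynomial $Q$ has $Y$-degree $O(1)$, $Z$-degree $O(\ell)$, and coefficients of height $O(n)$.

*Proof.* Put $\delta=\gamma/4$ and $\eta=\sum_{j=1}^d1/j$. For an integer $\mu$, put $B=\lfloor(1+2\delta)\mu\rfloor$ and $w=(1+\delta)\mu(d+1)/\eta$. With indices $0\le j\le d$, define
$$\mathcal M=\Big\{c\in\mathbb Z_{\ge0}^{d+1}:\sum c_j\le B,\ \sum jc_j\le w\Big\},$$
$$\mathcal N=\Big\{b\in\mathbb Z_{\ge0}^{d+1}:\sum(j+1)b_j\le w+\mu\Big\}.$$

The simplex $\{x\in\mathbb R_{\ge0}^d:\sum_{j=1}^d jx_j\le w\}$ has volume $w^d/(d!)^2$. The mean of $\sum x_j$ on it is $w\eta/(d+1)=(1+\delta)\mu$. Hence, as $\mu\to\infty$ with $d$ fixed,
$$|\mathcal M|\ge(1-o(1))\,\delta\mu\frac{w^d}{(d!)^2},\qquad|\mathcal N|\sim\frac{(w+\mu)^{d+1}}{((d+1)!)^2}.$$
It follows that
$$\limsup_{\mu\to\infty}\frac{|\mathcal N|}{|\mathcal M|}\le\frac{(1+\delta)\exp(\eta/(1+\delta))}{\delta(d+1)\eta}.$$
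The right side tends to $0$ as $d\to\infty$. Fix constants $d,\mu$ with $|\mathcal N|\le\delta|\mathcal M|/(2L)$.

Let $Q$ be a combination of the monomials $Z^kY^c$, for $k\le\ell B$ and $c\in\mathcal M$, with coefficients of height at most $\delta\mu n+g$. There are more than $\delta\mu n(\ell B+1)|\mathcal M|$ unknowns.

For each $P_i$ and $y\in S_i$, take a local parameter $T$ at $P_i$ and substitute
$$Y_0=y(Z)+TU_0,\qquad Y_j=TU_j+\sum_{k<j}\binom jk(\partial^{j-k}T)U_k\quad(j\ge1).$$
Require the result to vanish modulo $T^\mu$. Give $Z,T,U_j$ the weights $0,-1,j+1$. Every term in the substitute for $Y_j$ has weight at most $j$. So, modulo $T^\mu$, only monomials $U^b$ with $b\in\mathcal N$ occur. The total number of linear conditions is at most $nL\mu(2\ell B+1)|\mathcal N|$, which is less than the number of unknowns. Choose a nonzero solution.

If $f(P_i)=y(z)$, write $f=y(z)+Tu$ and set $U_j=\partial^ju$. This shows that $Q(z,f,\dots,\partial^df)$ vanishes to order at least $\mu$ at $P_i$. Its height is at most
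$$\delta\mu n+g+B(m+3dg)\le\mu(m+3\delta n)+O(g)<\mu(m+\gamma n).$$
So it is zero for every close pair. ∎

The second lemma is a parametric form of the subfield interpolation of [GX].

**Lemma 6.** There are $1\le t=O(1)$ and $a_1,\dots,a_t\in\mathcal O[Z]$, with $a_t\ne0$, such that every close pair satisfies
$$\sum_{j=1}^ta_j(z)\,\sigma^jf=0.\tag{2}$$
The $a_j$ have small degree and coefficients of height at most $n$.

*Proof.* Put $t_0=\lceil4L/\gamma\rceil$. Seek $a_1,\dots,a_{t_0}$ of degree at most $\ell p^{t_0}$, with coefficients of height at most $\gamma n/2+g$. Require
$$\sum_j a_j(P_i,Z)\,y(Z)^{p^j}=0\qquad(1\le i\le n,\ y\in S_i).$$
There are more than $2nL(\ell p^{t_0}+1)$ unknowns and at most $nL(2\ell p^{t_0}+1)$ conditions. Choose a nonzero solution, and let $t$ be its last nonzero index.

By (1), the left side of (2) vanishes at every agreement point. Its height is less than $m+\gamma n$, so it is zero. ∎

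## 4. From a differential equation to an algebraic equation

**Proposition 7.** Let $\mathcal B\subseteq\mathbb F\times\mathcal O^s$ be a set of tuples $(z,f_1,\dots,f_s)$ with all $\operatorname{ht}f_i\le H$, and assume $N>4g+4+512H$. Let
$$a\in\mathcal O[Z],\qquad U,F_1,\dots,F_s,\lambda_1,\dots,\lambda_s\in\mathcal O[Z,Y_1,\dots,Y_s]$$
have total degree at most $\kappa$, where $\kappa\ge1$, and let each $\lambda_i$ have $Y$-degree at most $1$. Put $\Phi_i=aY_i^p-\lambda_i$. Suppose that, on evaluating at any tuple of $\mathcal B$:

* **(a)** $U\,\partial f_i=F_i$ for all $i$;
* **(b)** each $\Phi_i$ vanishes at every rational point other than $P_\infty$;
* **(c)** $aU\ne0$ and $\operatorname{ht}(aU)\le N/4$.

Then some nonzero $R\in K[Z,Y_1]$ of degree $(p\kappa)^{O_s(1)}$ vanishes on $\mathcal B$.

Say that a polynomial has *type* $(D,J)$ if its total $Y$-degree is at most $D$ and its $Z$-degree is less than $J$. Let $h(D,J)$ be the $K$-dimension of the space of functions $\mathcal B\to K$ given by such polynomials over $K$. Splitting a polynomial as $b_0+Z^Jb_1$ shows that
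$$h(D,2J)\le2h(D,J).\tag{3}$$

Let $\mathcal P$ be the set of rational points $P\ne P_\infty$ where $\partial$ does not vanish. For $P\in\mathcal P$, let $\mathcal B_P$ consist of the tuples for which $aU$ is nonzero at $P$. By (c), each tuple lies in $\mathcal B_P$ for at least $N-1-g-N/4\ge N/2$ points $P$.

The next lemma says that vanishing to high order at $P$ imposes few conditions.

**Lemma 8.** Let $j\ge s$, $\mu=pj$, $D=2\mu$ and $P\in\mathcal P$. The polynomials over $\mathcal O_P$ of type $(64D,J)$ induce an $\mathbb F$-space of functions $\mathcal B_P\to\mathcal O_P/\mathfrak m_P^\mu$ of dimension at most
$$\mu\,h(D,\,J+136\kappa^2\mu^3).$$

*Proof.* Let $T$ be a local parameter at $P$. Since $\partial T$ is a unit, $\partial_T=(\partial T)^{-1}\partial$ is the derivation $d/dT$ of $\mathcal O_P$. For $u\in\mathcal O_P$,
$$\sum_{k=0}^{p-1}\frac{(-T)^k}{k!}\partial_T^ku\equiv u(P)\pmod{T^p},\tag{4}$$
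as one checks on powers of $T$. All congruences below are between values on $\mathcal B_P$, where $a$ and $U$ are units.

*Products of the $\Phi_i$.* By (a) and induction on $k$, the $k$-th derivative of the value of $\Phi_i$ equals $A_{i,k}/U^{2k}$. Here $A_{i,k}$ is a fixed polynomial over $\mathcal O_P$ of degree at most $\kappa+p+2k\kappa$. By (b) and (4),
$$U^{2p}\Phi_i+TA_i\equiv0\pmod{T^p}$$
for a polynomial $A_i$. Both $A_i$ and $U^{2p}\Phi_i$ have degree at most $4p\kappa$. Multiplying $j$ such congruences gives
$$\Phi_{i_1}\cdots\Phi_{i_j}\equiv TU^{-2\mu}A\pmod{T^\mu},\qquad\deg A\le4\mu\kappa,\tag{5}$$
where $A$ depends on the indices.

*Reduction.* Let $b$ have type $(D',J')$ with $D'\ge D$. Repeatedly multiply by $a$ and replace $aY_i^p$ by $\Phi_i+\lambda_i$. After $D'$ rounds, $a^{D'}b$ is a sum of products of $\Phi_i$'s times monomials whose $Y$-exponents are all less than $p$. Every term has type $(D',J'+\kappa D')$.

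To the terms with at least $j$ factors $\Phi_i$, apply (5). The other terms have $Y$-degree at most $p(j-1)+s(p-1)\le D$. Call their sum $r$.

The functions on $\mathcal B$ given by polynomials over $\mathcal O_P$ of type $(D,J'+\kappa D')$ form a finitely generated torsion-free $\mathcal O_P$-module. It is therefore free, of rank $h(D,J'+\kappa D')$. Let $V_0$ be the $\mathbb F$-span of a basis. As functions, $r=v_0+Tr'$, where $v_0\in V_0$ and $r'$ has the same type. Altogether,
$$a^{D'}b\equiv v_0+TU^{-2\mu}b'\pmod{T^\mu},\tag{6}$$
where $b'$ has type
$$(D'',J'')=(D'+4\mu\kappa,\ J'+\kappa D'+4\mu\kappa).$$

*Iteration.* Let $V(D',J')$ be the space of functions $\mathcal B_P\to\mathcal O_P/T^\mu$ induced by polynomials of type $(D',J')$. By (6),
$$\dim T^iV(D',J')\le h(D,J'')+\dim T^{i+1}V(D'',J'').$$
Apply this for $i=0,\dots,\mu-1$, starting from $(64D,J)$. The last remainder is zero. Throughout, the first parameter is at most $128\mu+4\kappa\mu^2$. The second is therefore at most $J+136\kappa^2\mu^3$. ∎

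*Proof of Proposition 7.* Take $\mu,D$ as in Lemma 8 and $J\ge136\kappa^2\mu^3$. We claim that
$$h(64D,J)\le8h(D,J).\tag{7}$$

Suppose not. Choose $h(64D,J)$ monomials of type $(64D,J)$ that are $K$-independent on $\mathcal B$. Their combinations with coefficients of height at most $\mu N/4+g$ form an $\mathbb F$-space of dimension greater than $2\mu N\,h(D,J)$.

By Lemma 8 and (3), vanishing to order $\mu$ at $P$ on all of $\mathcal B_P$ imposes at most $2\mu\,h(D,J)$ conditions. So some nonzero combination $b$ satisfies these conditions for every $P\in\mathcal P$. At any tuple, the value of $b$ then has at least $\mu N/2$ zeros counted with multiplicity. Its height is at most
$$\mu N/4+g+128\mu H<\mu N/2.$$
Thus $b$ vanishes on $\mathcal B$, contradicting independence. This proves (7).

Put $D_i=2ps\cdot64^i$. Let $k$ be least with $8^k\ge(D_0+1)^s$, and put $J=136\kappa^2D_k^3$. Iterating (7) gives
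$$h(D_k,J)\le8^k(D_0+1)^sJ\le64^kJ<(D_k+1)J.$$
So the monomials $Z^iY_1^c$, for $i<J$ and $c\le D_k$, are dependent on $\mathcal B$. Finally, $D_k\le64D_0(D_0+1)^{2s}$, which gives the degree bound. ∎

**Corollary 9.** After discarding a small number of values of $z$, all remaining close pairs satisfy $R(z,f)=0$ for one nonzero $R\in K[Z,Y]$ of small degree.

*Proof.* Put $Q_0=Q$. Let $Q_{i+1}$ be the partial derivative of $Q_i$ with respect to the highest-indexed $Y$-variable occurring in it. Since $p$ exceeds the $Y$-degree of $Q$, these derivatives are nonzero. After $O(1)$ steps we reach a nonzero element of $\mathcal O[Z]$. Discard its roots and the roots of $a_t$.

For each remaining pair there is an $i$ such that $Q_i$ vanishes at $(z,f,\partial f,\dots)$ and $Q_{i+1}$ does not. This divides the pairs into $O(1)$ classes. Fix one class, and let $Y_r$ be the highest variable in $Q_i$. We apply Proposition 7 to the functions
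$$f_{j,k}=\sigma^j\partial^kf\qquad(0\le j<t,\ 0\le k\le r),$$
with $f_{0,0}=f$ listed first. Take $H=m+3dg$, $a=a_t^{r+1}$, and
$$U=\prod_{j<t}(\sigma^jQ_{i+1})(Z,Y_{j,0},\dots,Y_{j,r}).$$

For (a), we have $\partial f_{j,k}=f_{j,k+1}$ when $k<r$. Differentiating $Q_i=0$ expresses $Q_{i+1}\cdot\partial^{r+1}f$ as a polynomial in $z,f,\dots,\partial^rf$. Applying $\sigma^j$ handles $k=r$.

For (b), we have $\sigma f_{j,k}=f_{j+1,k}$ when $j<t-1$. Differentiating (2) shows inductively that $a_t^{k+1}\sigma f_{t-1,k}$ is a linear form in the $f_{j,k'}$, with coefficients in $\mathcal O[Z]$. So each $a\,\sigma f_{j,k}$ is such a linear form, and (b) follows from (1).

For (c), the value of $aU$ is nonzero and has height $O(n)$. Condition $(*)$ gives (c) and the required lower bound on $N$.

Here $s=O(1)$ and $\kappa$ is small. Multiply the resulting polynomials $R$ over all classes. ∎

## 5. Frobenius descent and the proof of Theorem 1

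Let $\Omega$ be an algebraic closure of $\mathbb F(Z)$. The next statement is a form of Drinfeld's lemma [Dr]. Its proof uses Lang's theorem: an injective $p^e$-semilinear endomorphism of a finite-dimensional $\Omega$-vector space has a basis of fixed vectors.

**Lemma 10.** Let $\mathcal K/K(Z)$ be a finite extension to which $\sigma$ extends as an endomorphism. Then $\mathcal K$ embeds over $K(Z)$ in $\Omega(\mathcal Y)$, for some smooth projective curve $\mathcal Y$ covering $\mathcal X$ and defined over $\mathbb F$.

*Proof.* On $\mathbb F(Z)$, the map $\sigma$ is the $p$-th power map. Together with the $p$-th power map of $\Omega$, it defines an endomorphism of $\mathcal K\otimes_{\mathbb F(Z)}\Omega$. This ring is a finite algebra over $\Omega(\mathcal X)$, so its spectrum is finite. Some prime is therefore fixed under pullback by a power of the endomorphism, say the $e$-th.

The residue field $\mathcal K'$ at that prime contains $\mathcal K$. It has an endomorphism $\tau$ that fixes $\mathbb F_p(\mathcal X)$ and is the $p^e$-th power map on $\Omega$.

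Choose a nonconstant $x\in\mathbb F_p(\mathcal X)$, and put
$$M_j=\{u\in\mathcal K':u\text{ is integral over }\Omega[x],\ u/x^j\text{ is integral over }\Omega[1/x]\}.$$
These Riemann–Roch spaces are finite-dimensional and $\tau$-stable, and they generate $\mathcal K'$. By Lang's theorem they are spanned by fixed elements.

The minimal polynomial over $\Omega(x)$ of a fixed element is itself fixed, so its coefficients lie in $\mathbb F_{p^e}(x)$. Hence $\mathcal K'=K'\Omega$ for a finite extension $K'=\mathbb F(\mathcal Y)$ of $K$. Since $\mathbb F$ is algebraically closed and $x$ is transcendental over $\Omega$, this compositum is $\Omega(\mathcal Y)$. ∎

*Proof of Theorem 1.* Take $R$ from Corollary 9, and discard the roots of its leading coefficient in $Y$. If $R$ does not involve $Y$, no pairs remain, so assume that it does.

**Step 1: split the pairs among curves.** To each remaining pair in $\mathcal A$, attach the $K$-point $(z,f,\sigma f,\dots,\sigma^{t-1}f)$. It lies on the variety
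$$(\sigma^jR)(Z,X_j)=0\quad(0\le j<t)$$
in $\mathbb A_K^{t+1}$. This variety is finite over the $Z$-line wherever the leading coefficients are nonzero. So every irreducible component through an attached point is a curve dominating that line. By Bézout's inequality, the sum of their degrees is small.

Let $V$ be such a component, and put $X_t=-\sum_{j=1}^{t-1}a_jX_j/a_t$. For $A\in K[Z,X_0,\dots,X_{t-1}]$, define
$$A^*=(\sigma A)(Z,X_1,\dots,X_t)\in K(V).$$
If $A$ vanishes on $V$, then (2) shows that $A^*$ vanishes at every attached point on $V$.

The curve $V$ is cut out set-theoretically by polynomials of degree at most $\deg V$. By Bézout, either $V$ has a small number of attached points, or $A^*=0$ for each of these polynomials. In the second case $A^*=0$ for every $A$ vanishing on $V$.

If $V$ is not geometrically irreducible, its $K$-points lie on all of its conjugate geometric components. There are then at most $(\deg V)^2$ of them.

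After discarding a small number of values of $z$, we may therefore assume that $V$ is geometrically irreducible and that $A\mapsto A^*$ factors through $K[V]$. This map is injective: every nonzero ideal of $K[V]$ contains a nonzero element of $K[Z]$, and $\sigma$ is injective on $K[Z]$. So $\sigma$ extends to $K(V)$, and Lemma 10 applies.

**Step 2: reduce at an evaluation point.** Let $R_V\in K[Z,Y]$ be the irreducible factor of $R$ with $R_V(Z,X_0)=0$ on $V$. By Lemma 10, it has a root in $\Omega(\mathcal Y)$.

Since $V$ is geometrically irreducible, all roots of $R_V$ are conjugate over $\mathbb F(\mathcal Y)(Z)$. The extension $\Omega(\mathcal Y)/\mathbb F(\mathcal Y)(Z)$ is normal, with automorphism group $\operatorname{Aut}(\Omega/\mathbb F(Z))$. So all the roots lie in $\Omega(\mathcal Y)$, and this group permutes them transitively.

Fix $i$. Scale $R_V$ by an element of $K$ so that its coefficients are regular at $P_i$ and its reduction $\overline R_i\in\mathbb F[Z,Y]$ is nonzero. Choose a point of $\mathcal Y(\mathbb F)$ above $P_i$. Evaluation there commutes with $\operatorname{Aut}(\Omega/\mathbb F(Z))$. By Gauss's lemma, the roots of $\overline R_i$ in $\Omega$ are the finite values of the roots of $R_V$. They are therefore all conjugate over $\mathbb F(Z)$.

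This leaves two cases.

* Some $y_i\in S_i$ is a root of $\overline R_i$. Then $\overline R_i=c(Z)(Y-y_i(Z))^k$. Call $i$ *matched*, and call the roots of $c$ *irregular* at $i$.
* No element of $S_i$ is a root. Call the roots of the nonzero polynomial $\prod_{y\in S_i}\overline R_i(Z,y(Z))$ *irregular* at $i$.

In both cases the number of irregular values is small, uniformly in $i$. Every pair on $V$ satisfies $\overline R_i(z,f(P_i))=0$. So, if $z$ is not irregular at $i$, the pair agrees at $i$ exactly when $i$ is matched, and then $f(P_i)=y_i(z)$.

**Step 3: interpolate.** Discard the values of $z$ that are irregular for at least $\gamma n/(\ell+2)$ indices. By double counting, their number is small.

Take any $\ell+2$ remaining pairs on $V$. The first agrees at $m+\gamma n$ or more indices, and fewer than $\gamma n$ indices are irregular for at least one of the pairs. So there are more than $m$ matched indices at which all these pairs satisfy $f(P_i)=y_i(z)$.

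If at most $\ell$ distinct values of $z$ remain on $V$, discard them. Otherwise let $v$ interpolate $\ell+1$ pairs with distinct $z$. For any further pair $(z,f)$ on $V$, the function $f-v(z)\in\mathcal L(G)$ vanishes at more than $m$ points, because $\deg y_i\le\ell$. Hence $f=v(z)$.

Each component contributes at most one $v$ and a small number of discarded values. This proves the theorem. ∎

## 6. Decoding and proximity gaps

*Proof of Theorem 3.* We use the standard counting arguments, as in [GG, LXYZ]. Apply Theorem 1 with $S_i=\{u(Z)_i\}$. For each resulting $v$, let $\Delta_v$ be the set of $i$ for which $v(Z)(P_i)\ne u(Z)_i$ as polynomials. For $i\in\Delta_v$, the two sides agree for at most $\ell$ values of $z$.

For part 1, put $k=\ell+\lceil\ell/\varepsilon\rceil$. By pigeonhole, there is a $v$ whose value $v(z)$ gives a codeword within distance $e$ of $u(z)$ for $k$ values of $z$. Counting disagreements gives $|\Delta_v|(k-\ell)\le ke$. Thus $|\Delta_v|\le(1+\varepsilon)e$, and the coefficients of $v$ give the required codewords.

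For part 2, exclude the exceptional values. Also exclude every $z$ with $v(z)(P_i)=u(z)_i$ for some $v$ and some $i\in\Delta_v$. This removes at most $M+M\ell n$ values. For any other $z$, a codeword agreeing with $u(z)$ on $A$ comes from some $v(z)$, and $A$ avoids $\Delta_v$. ∎

For algorithms, the function field is given by a multiplication table over $\mathbb F_p(x)$. We use the standard algorithms for integral bases, places, Riemann–Roch spaces and local expansions [He, Di]. With Berlekamp's factoring algorithm, they run deterministically in time polynomial in $p$ and the sizes involved.

*Proof of Theorem 2.* Apply Theorem 1 over the infinite field $\mathbb F$, with $\ell=0$. Closeness does not depend on $z$, and some $z$ is not exceptional. This gives the bound $p^C$.

For the algorithm, work over $\mathbb F_q$ and omit $Z$. Lemmas 5 and 6 only require solving linear systems. For each class in Corollary 9, we compute $R$ as follows, with $D_0,\dots,D_k$ as in the proof of Proposition 7.

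Maintain a vector space $I$, over the function field, of polynomials of degree at most $D_k$ known to vanish on the class. Start with $I=0$. Let $h_I(D)$ be the dimension of the space of polynomials of degree at most $D$ modulo $I$.

The proof of Lemma 8 works with $h_I$ in place of $h$, using the free module $\mathcal O_P[Y]_{\le D}/(I\cap\mathcal O_P[Y]_{\le D})$. A monomial basis of this module is found by Gaussian elimination with pivots of least valuation. Iterating (6) then gives an explicit linear map, sending $b$ to the $\mu$ successive terms $v_0$. Its rank is at most $\mu h_I(D)$, and every $b$ in its kernel vanishes to order $\mu$ at $P$ on $\mathcal B_P$.

Suppose $h_I(D_{i+1})>8h_I(D_i)$ for some $i<k$. Run the interpolation that proved (7), using monomials independent modulo $I$. It yields a polynomial $b\notin I$ vanishing on the class. Add it to $I$.

After $p^{O(1)}$ additions no such $i$ remains. Then $h_I(D_k)\le64^k\le D_k$, so $I$ contains a nonzero polynomial $R$ in $Y_1$ alone.

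Every added polynomial has coefficients of height $Np^{O(1)}$, and $N\le3pn$. The same bound holds for all minors arising in the elimination, so all computations have polynomial size.

Finally, find the roots of $R$ in $\mathcal L(G)$ by expanding at a rational point to precision $m+1$, as in [RR]. Keep those with enough agreement. ∎

## 7. Constructing the curves

We use Serre's class field towers [Se] and show how to compute their levels.

**Proposition 11.** Fix an odd $k\ge3$ and a sufficiently large prime $p$. For every $i\ge0$ there is a curve over $\mathbb F_p$ of genus $2^ik+1$ with at least $2^i(k^2-1)$ rational points. It can be constructed deterministically in time $2^{O_{k,p}(i+1)}$.

*Proof.* **Existence.** Choose $A\subset\mathbb F_p$ of size $2k+4$. By Weil's bound for character sums, for large $p$ there are $(k^2-1)/2$ elements $b$ such that $b-a$ is a nonzero square for all $a\in A$. Put
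$$F=\mathbb F_p(x),\qquad K_0=F\Big(\sqrt{\textstyle\prod_{a\in A}(x-a)}\Big).$$
The field $K_0$ has genus $k+1$. Let $S$ consist of its $k^2-1$ rational places above the chosen elements $b$.

Adjoining all $\sqrt{(x-a)(x-a')}$, for $a,a'\in A$, gives an unramified elementary abelian $2$-extension of $K_0$ of rank $2k+2$ in which $S$ splits. By the Golod–Shafarevich criterion [Sc], rank at least $2+2\sqrt{|S|+1}$ implies that the maximal unramified pro-$2$ extension $\mathcal T/K_0$ in which $S$ splits is infinite. Our rank equals this bound.

The extension $\mathcal T/F$ is Galois, with pro-$2$ group. So every finite Galois subextension $K_i/F$ has a quadratic extension $K_{i+1}\subset\mathcal T$ that is Galois over $F$. The Hurwitz formula and the splitting of $S$ give the stated genus and point count.

**Construction.** Suppose we know $K_i$ and the action of $\Gamma=\operatorname{Gal}(K_i/F)$. Write a suitable next field as $K_i(\sqrt{\alpha_0})$. For $s\in\Gamma$ we have $s(\alpha_0)=w_s^2\alpha_0$ with $w_s\in K_i^*$, and
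$$c(s,t)=w_s\,s(w_t)/w_{st}$$
is a $2$-cocycle with values in $\{\pm1\}$. Changing the signs of the $w_s$ gives any representative of its class.

Only places in $A$ ramify in $K_i/F$, so $\dim H^1(\Gamma,\mathbb F_2)\le|A|+1$. The Hochschild–Serre spectral sequence, applied along a central series with factors of order $2$, gives
$$\dim H^2(\Gamma,\mathbb F_2)\le(|A|+2)\log_2|\Gamma|.$$
We can therefore list representatives of all the classes in time polynomial in $|\Gamma|$, by linear algebra.

For each representative $c$, form the crossed product algebra $\bigoplus_sK_ie_s$, where $e_s\beta=s(\beta)e_s$ and $e_se_t=c(s,t)e_{st}$. For the correct class, $c$ is a coboundary in $K_i^*$, so this is a full matrix algebra over $F$.

Ivanyos, Kutas and Rónyai [IKR, Theorem 1] compute an explicit isomorphism from such an algebra to a matrix algebra, in deterministic polynomial time for fixed $p$. Run their algorithm with its time bound, and skip $c$ if it does not return an isomorphism.

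The resulting simple module is one-dimensional over $K_i$. Choose a nonzero vector $v$ in it and write $e_sv=u_sv$. Then $u_s\,s(u_t)/u_{st}=c(s,t)$. By Hilbert's Theorem 90, the linear system $s(\alpha)=u_s^2\alpha$ has a nonzero solution, which we compute.

For the correct class, $w_s/u_s$ is a $1$-cocycle, so it equals $s(\beta)/\beta$ for some $\beta\in K_i^*$. Hence
$$\alpha_0=r\alpha\beta^2\quad\text{for some }r\in F^*.$$

Scale $\alpha$ so that its coordinates in an integral basis over $\mathbb F_p[x]$ are coprime polynomials. Above any finite prime outside $A$, the valuations of $\alpha$ have equal parity and minimum zero, so they are all even. Modulo squares, $r$ is therefore a constant times a product of factors $x-a$ with $a\in A$.

Try all $2^{|A|+1}$ possibilities. Keep one for which $K_i(\sqrt{r\alpha})/K_i$ is quadratic, unramified, and split above $S$. Any such field is a valid $K_{i+1}$. Its automorphisms extend each $s$ by $\sqrt{r\alpha}\mapsto\pm u_s\sqrt{r\alpha}$.

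Finally, pass to a reduced integral basis [He]. In such a basis, the multiplication table and the automorphisms have entries of degree $O(g+|\Gamma|)$, where $g$ is the new genus. So the description at each level has size polynomial in $2^i$, and the total time is polynomial in $2^i$. ∎

*Proof of Theorem 4.* Let $C=C(\gamma/2,L)$, which we may take to be at least $4/\gamma$. Fix an odd $k\ge2C^2+1$. For large $n$, take the least $i$ with $2^i(k^2-1)\ge Cn$. The curve from Proposition 11 has $N\ge Cn$ and
$$g\le2^i(k+1)<\frac{2Cn}{k-1}\le\frac nC.$$
So $(*)$ holds. Choose any $n+1$ rational points as $P_1,\dots,P_n,P_\infty$, and put $m=\lceil\rho n\rceil+g$. The code has rate at least $\rho$, and $m+\gamma n/2\le(\rho+\gamma)n$ for large $n$. Theorems 2 and 3 now apply. ∎
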